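\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\def\R{\mathbb R}
\def\CM{\mathcal M}
\def\CS{\mathcal S}
\def\CN{\mathcal N}
\def\eps{\varepsilon}
\def\vf{\varphi}

\title[Large deviations for the random Lorentz gas]{Quenched large deviations for the random Lorentz gas with finite horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a planar Lorentz gas with finite horizon whose scatterers are random discs at fixed density, we prove that the trajectory satisfies a full quenched Large Deviations Principle, with a deterministic convex rate function. The law of the discs is only assumed to be ergodic, with bounded correlation functions. Neither the disorder nor the deviation has to be small.
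\end{abstract}
\maketitle

\section{Introduction}

Let a particle move at unit speed in the plane and bounce elastically off a fixed family $\omega$ of disjoint discs. When $\omega$ is drawn from a translation invariant law, this is the random Lorentz gas. Birkhoff's theorem, applied to the configuration seen from the particle, gives a law of large numbers for the position $X_t$ (see \cite{AL}).

We ask how unlikely the other velocities are when $\omega$ is frozen and only the initial condition is random. That is, we look for a function $I$, independent of $\omega$, such that for almost every $\omega$ and every Borel set $B$,
\begin{equation}\label{ldp}
\begin{split}
-\inf_{B^\circ}I&\le\liminf_{t\to\infty}\frac1t\log\mathbf P_\omega\Big(\frac{X_t}t\in B\Big)\\
&\le\limsup_{t\to\infty}\frac1t\log\mathbf P_\omega\Big(\frac{X_t}t\in B\Big)\le-\inf_{\overline B}I.
\end{split}
\end{equation}
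This is the \emph{quenched} Large Deviations Principle (LDP).

For random walks in random environment, \eqref{ldp} is due to Zerner \cite{Ze} and Varadhan \cite{Va}. For the periodic gas with finite horizon, it follows near the mean from \cite{MN,RY}. Much less is available without periodicity. Recurrent configurations are ergodic \cite{Le1} and K-mixing \cite{CL}. Aimino and Liverani \cite{AL} conjectured a reduction to a walk with weak memory, and such a comparison was obtained for gases with lazy gates \cite{DL1}; see also the survey \cite{DL2}. The limit theorems of \cite{DSV} and \cite{LT} concern, respectively, a perturbation in a bounded region and a vanishing density. We know of no published LDP, even near the mean, for a random Lorentz gas at fixed density. We prove \eqref{ldp} for all velocities, and for the whole path.

The usual way to a quenched LDP, due to Sznitman \cite{Sz} and Zerner \cite{Ze}, is to concatenate paths and apply the subadditive ergodic theorem. We follow it in the last section. In a billiard it meets two obstacles. First, nothing like ellipticity allows us to lead the particle to a prescribed place; we use head-on collisions instead. Second, an orbit may be so tightly squeezed between near tangencies that it cannot be glued to another one. We show that the disorder makes such orbits superexponentially rare. The device of discarding, at superexponential cost, the orbits which come too often near a discontinuity set appears for return times in Leplaideur and Saussol \cite{LS}.

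\section{Statements}

Throughout, we fix $r_0,\tau_0\in(0,1]$ and $\tau_1<\infty$. A \emph{table} is a family $\omega$ of closed discs in $\R^2$, with radii in $[r_0,1]$ and mutual distances at least $\tau_0$, such that every closed segment of length $\tau_1$ meets one of them. The set of tables is compact for local convergence. We identify a disc with the pair $(o,r)$ of its centre and radius, and $|O-P|$ is the distance between the centres of $O$ and $P$.

Let $\mathbb P$ be a probability on the set of tables. We assume:
\begin{enumerate}
\item[(H1)] $\mathbb P$ is invariant and ergodic under a rank two lattice $\Gamma$ of translations.
\item[(H2)] There are $\zeta<\infty$ and a probability $\pi$ on $[r_0,1]$ such that, for every $k$ and every measurable $F\ge0$,
\[
\mathbb E\sum_{O_1,\dots,O_k\in\omega\text{ distinct}}F(O_1,\dots,O_k)\le\zeta^k\int F\,\prod_{i=1}^k do_i\,\pi(dr_i).
\]
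\end{enumerate}
Condition (H2) is Ruelle's bound on the correlation functions.

The law $\mathbf P_\omega$ of the initial position and direction is \emph{admissible} if it has a bounded density with compact support, which is bounded away from zero on some nonempty open set. The rescaled path $\xi_t(s)=(X_{st}-X_0)/t$, $0\le s\le1$, belongs to the space $\mathcal L$ of $1$-Lipschitz paths starting at $0$. This space is compact for the uniform norm.

\begin{theorem*}
Assume (H1) and (H2). There is a convex lower semicontinuous function $I:\R^2\to[0,\infty]$, finite near $0$ and with $I(0)=0$, such that for $\mathbb P$-almost every $\omega$ and every admissible $\mathbf P_\omega$:
\begin{enumerate}
\item the paths $\xi_t$ satisfy the LDP in $\mathcal L$, with speed $t$ and rate function $\mathcal I(\xi)=\int_0^1I(\xi'(s))\,ds$;
\item in particular, \eqref{ldp} holds for every Borel set $B\subset\R^2$.
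\end{enumerate}
Moreover $I(v)=\sup_{\lambda>0}\{\alpha_\lambda(v)-\lambda\}$, where the $\alpha_\lambda$ are the Lyapunov exponents of Proposition~\ref{shape}.
\end{theorem*}

\begin{example}
Take a periodic table whose gaps exceed $2a$, and whose horizon remains finite when all the radii are decreased by $a$. Move the centres by i.i.d.\ vectors with a bounded density supported in the ball of radius $a$. Then the theorem applies. This includes the randomly displaced triangular gas of \cite{Le2}.
\end{example}
\begin{proof}
Every realization is a table, and (H1) holds because $\Gamma$ acts as a factor of a Bernoulli shift. Let $\pi$ be uniform on the finite set of radii. The intensity measure of the discs is at most $\zeta\,do\,\pi(dr)$ for some $\zeta$, and independence gives (H2).
\end{proof}

\begin{remark}
Hypothesis (H2) requires every disc to be random, so it excludes models with a fixed periodic backbone such as that of \cite{AL}. We do not study the smoothness or the zero set of $I$.
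\end{remark}

\textit{Outline of the proof:} Section~\ref{s-hyp} gathers the hyperbolic estimates. In Section~\ref{s-conn} we connect any unstable curve to any stable curve, and we define a supermultiplicative quantity $Q$. In Section~\ref{s-tame} we show that $Q$ accounts for all the orbits which we call tame. These three sections hold for every table. In Section~\ref{s-wild} we use (H2) to discard the other orbits. Section~\ref{s-ldp} concludes with (H1).

\section{Hyperbolicity of an aperiodic table}\label{s-hyp}

We first recall the classical local theory from \cite[Chapters 4 and 5]{CM}. Its estimates involve only the bounds on curvatures and free paths, so they hold uniformly over all tables (see also \cite{Le1,SYZ}). We then study orbits which stay away from the singularities. The letters $c,C$ denote positive constants depending only on $r_0,\tau_0,\tau_1,\zeta$.

\subsection{The collision map}

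Let $\CM_O=\partial O\times[-\frac\pi2,\frac\pi2]$, with the arc length and the reflection angle $\vf$ as coordinates, and let $\CM$ be the disjoint union of the $\CM_O$. The collision map $T$ preserves the measure $\mu$ of density $\cos\vf$. The involution $\iota:\vf\mapsto-\vf$ satisfies $\iota T=T^{-1}\iota$. We write $z_k=T^kz$; the disc of $z_k$ is $O_k$, and $t_k(z)$ is the time taken to reach it.

Let $\CS$ be the set of $z$ such that $z$ or $Tz$ is tangential. In each $\CM_O$ it lies in the union of $\partial\CM_O$ and of at most $C$ decreasing curves. The map $T$ is a diffeomorphism from $\CM\setminus\CS$ onto $\CM\setminus\iota\CS$. We say that $T^n$ is \emph{smooth} at $z$ if $z_0,\dots,z_{n-1}\notin\CS$. We set
\[
d(z)=\min(r_0,\operatorname{dist}(z,\CS)),\qquad d'(z)=d(\iota z),\qquad J_n(z)=\|DT^n(z)\|.
\]
The entries of the matrix $-\cos\vf(z_1)\,DT(z)$ lie in $[c,C]$ and are Lipschitz functions of $(z,z_1)$. Hence, if the orbits of $y$ and $z$ hit the same discs,
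\begin{equation}\label{dist}
\Big|\log\frac{J_n(y)}{J_n(z)}\Big|\le C+C\sum_{k=1}^n\frac{|y_k-z_k|}{\min(\cos\vf(y_k),\cos\vf(z_k))}.
\end{equation}
The image of the ball $B(z,d(z)/2)$ avoids $\iota\CS$, and $\|DT^{-1}\|\le C/d(z)$ on it. Therefore
\begin{equation}\label{square}
d'(Tz)\ge c\,d(z)^2 .
\end{equation}

\subsection{Stable and unstable curves}

\emph{Unstable curves} are open arcs with slope in $[1/r,1/r+1/\tau_0]$, where $r$ is the radius of the disc, and with uniformly Lipschitz derivative. Curvature stays bounded under iteration. So we may choose this class to contain the straight segments of such slopes and the unstable manifolds, and to be closed under subarcs, smooth images and limits, the table being allowed to vary. \emph{Stable curves} are their images by $\iota$. The two families are uniformly transversal.

There is $\Lambda>1$ such that the expansion of $T^n$ along an unstable curve is comparable to $J_n$, and $J_n\ge c\Lambda^n$. In particular $J_{n+m}(z)$ is comparable to $J_n(z)J_m(z_n)$.

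We denote by $m_W$ the length measure on $W$, and by $|W|$ its length. We say that $W$ has \emph{radius} at least $\rho$ at $z$ if it extends by $\rho$ on both sides of $z$. The radius of $T^nW$ at $z_n$ refers to the image of the largest subarc around $z$ on which $T^n$ is smooth.

An unstable curve is \emph{homogeneous} if $|W|^{2/3}<C_0\inf_W\cos\vf$. We take $C_0$ so large that this holds inside each of the usual homogeneity strips. A \emph{branch of order $n$} of $W$ is a subarc $U$ on which $T^n$ is smooth, with $TU,\dots,T^nU$ homogeneous; its \emph{image} is $T^nU$. By \eqref{dist} and the expansion, $\log J_n$ and $t_n$ vary by at most $C$ on a branch.

We use three known results.
\begin{enumerate}
\item[(F1)] \emph{Growth lemma.} There is $\vartheta<1$ such that every unstable curve $W$ splits, up to a countable set, into branches $U$ of order $n$ with
\[
\sum_U|U|/|T^nU|\le C(\vartheta^n+|W|).
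\]
\item[(F2)] \emph{Absolute continuity.} Almost every point $z$ of an unstable curve $W$ has a stable manifold $W^s(z)$, taken maximal. The stable manifolds through a subset of $W$ of positive length cover a set of positive $\mu$-measure. We set $W^u(z)=\iota W^s(\iota z)$.
\item[(F3)] \emph{Local ergodicity.} Let $f^+$ and $f^-$ be measurable functions on $\CM_O$, constant on stable and on unstable manifolds respectively. If $f^+=f^-$ almost everywhere, then they are almost everywhere constant.
\end{enumerate}
For a curve lying in one strip, (F1) is the limit $\eps\to0$ of \cite[Theorem 5.52]{CM}. The general case follows after one iteration, since the pieces landing in the $k$th strip are expanded by at least $ck^2$. For (F2) see \cite[Chapter 5]{CM} and \cite[\S3]{Le1}. Property (F3) follows from Lenci's theorem \cite[\S4]{Le1}, \cite[\S2]{Le2}: almost every two points of $\CM_O$ are joined by a finite chain of stable and unstable manifolds, whose corners lie in any given set of full measure. That theorem does not require recurrence.

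The set $\{d<\eps\}$ meets an unstable curve in a length at most $C\eps$. Thus (F1) and \eqref{square} give, for all $n\ge0$,
\begin{equation}\label{tail}
m_W\{d(z_n)<\eps\}\le C\eps,\qquad m_W\{d'(z_{n+1})<\eps\}\le C\sqrt\eps .
\end{equation}
By Fubini's theorem the same bounds hold for $\mu$ restricted to any $\CM_O$.

We call an unstable curve \emph{long} if its length exceeds a small constant $\rho_0$, depending only on $r_0,\tau_0,\tau_1$. By (F1), if $\rho_0$ is small enough,
\begin{equation}\label{half}
\text{branches of order $n$ with long image cover half of $W$ when }\vartheta^n\le|W|.
\end{equation}

\begin{lemma}\label{size}
Set $u_n(z)=\min_{1\le k\le n}\Lambda^{n-k}d'(z_k)$. If an unstable curve $W$ has radius at least $\rho$ at $z$ and $T^n$ is smooth at $z$, then $T^nW$ has radius at least $c\min(\Lambda^n\rho,u_n(z))$ at $z_n$.
\end{lemma}
\begin{proof}
Follow $W$ from $z$ on one side, as long as $T^n$ is smooth. Either we reach the end of $W$, or the $k$th image of the arc ends on $\iota\CS$ for some $1\le k\le n$. In the second case this image has length at least $d'(z_k)$, and the remaining iterates expand it by at least $c\Lambda^{n-k}$.
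\end{proof}

\subsection{Clear segments}

A segment $z_0,\dots,z_n$ is \emph{$\delta$-clear} if
\[
d(z_k)\ge\delta_k:=\delta\Lambda^{-\min(k,n-k)/4}\qquad(0\le k\le n).
\]
We fix a sufficiently small constant $c_0$.

\begin{lemma}\label{clear}
Let $z_0,\dots,z_n$ be $\delta$-clear.

(a) An unstable curve of radius at least $\rho$ at $z_0$ has a branch $U\ni z_0$ of order $n$, with $|T^kU|\le c_0\delta_k^2$ for $k\le n$, whose image has radius at least $c\min(\delta^2,\Lambda^n\rho)$ at $z_n$.

(b) There is a stable curve $V$ of radius at least $c\delta$ at $z_0$, on which $T^n$ is smooth, with $|T^kV|\le c_0\delta\Lambda^{-k}$ for $k\le n$. For $y\in V$ the segment $y_0,\dots,y_n$ is $\delta/2$-clear, $J_n(y)\le CJ_n(z)$ and $|t_n(y)-t_n(z)|\le C$.
\end{lemma}
\begin{proof}
(a) Extend $U$ on each side of $z_0$ until this side has length $\rho$, or until its $k$th image has length $c_0\delta_k^2/2$ for some $k$. All the images then avoid $\CS$ and are homogeneous. The bound on the radius follows from $\Lambda^{n-k}\delta_k^2\ge\delta^2$.

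(b) Pull back a stable segment of radius $\delta/2$ at $z_n$. By Lemma~\ref{size} in reversed time we get a stable curve of radius at least $c\min_k\Lambda^k\delta_k\ge c\delta$, which we shorten as needed. The last assertions follow from the bound on $|T^kV|$ and from \eqref{dist}.
\end{proof}

\section{Connection of unstable curves to stable curves}\label{s-conn}

For an unstable curve $W$ and a set $V$, we write $W\to V$ if there are $z\in W$ and $n\ge0$ such that $T^n$ is smooth at $z$ and $z_n\in V$. This section is devoted to the following statement, in which the table is not assumed to be recurrent.

\begin{proposition}\label{connect}
In every table, $W\to V$ for every unstable curve $W$ and every stable curve $V$.
\end{proposition}

We first reach the set $\CN=\{\vf=0\}$ of head-on collisions, where the particle turns back. Note that $W\to\CN$, and $W\to V$ for stable $V$, are witnessed by transversal intersections. They therefore persist under small perturbations of the table and of the curves.

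Call $z$ \emph{typical} if it has a stable manifold, $d'(z_k)\ge\Lambda^{-k/2}$ for large $k$, and $\limsup_mu_m(z)>0$. By \eqref{tail} we have $m_W\{u_m<\eps\}\le C\sqrt\eps$ for all $m$. Hence the lemmas of Borel--Cantelli and Fatou show that $\mu$-almost every point is typical.

Let $z$ be typical and let an unstable curve $W$ meet $W^s(z)$ at $y$. Since $|y_k-z_k|\le C\Lambda^{-k}$, we have $d'(y_k)\ge d'(z_k)/2$ for large $k$. Lemma~\ref{size} thus gives a constant $c_1$ such that, for each $\rho>0$ and all large $m$,
\begin{equation}\label{pesin}
u_m(z)\ge\rho\quad\Longrightarrow\quad T^mW\text{ has radius at least $4c_1\rho$ at }y_m .
\end{equation}

\subsection{Existence of head-on collisions}

Let
\[
G_\rho=\{z:\ |\vf(z)|\le c_1\rho,\ \ d'(T^{-k}z)\ge\rho\Lambda^{-k}\text{ for all }k\ge0\}.
\]
If $z_m\in G_\rho$ then $u_m(z)\ge\rho$. So if a typical point $z$ visits some $G_\rho$ infinitely often, then \eqref{pesin} gives $W\to\CN$ for every unstable curve $W$ meeting $W^s(z)$.

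\begin{lemma}\label{G}
For every disc $O$ and all small $\rho$, we have $\mu(G_\rho\cap\CM_O)>0$.
\end{lemma}
\begin{proof}
By \eqref{tail} in reversed time, the conditions with $k>k_0$ remove from any stable curve a length at most $C\rho\Lambda^{-k_0}$. Fix $k_0$ such that this is less than $c_1\rho/2$. All but finitely many $x\in\CN\cap\CM_O$ satisfy $d'(T^{-k}x)>0$ for $k\le k_0$. For small $\rho$, the conditions with $k\le k_0$ then hold on the ball $B(x,c_1\rho)$. So $G_\rho$ contains half of each stable segment of length $c_1\rho$ in this ball, and we apply Fubini's theorem.
\end{proof}

The next proof uses a local limit in the sense of Benjamini and Schramm \cite{BS}, and Hopf's argument for the table seen from the particle, as in \cite[\S5]{Le2}.

\begin{lemma}\label{headon}
In every table, $W\to\CN$ for every unstable curve $W$.
\end{lemma}
\begin{proof}
Call $W$ \emph{trapped} if $W\not\to\CN$, and assume that a table $\omega_0$ has a trapped curve. Let $\Sigma_0$ be the set of its discs which carry a long trapped curve. Images of branches of a trapped curve are trapped, so $\Sigma_0\ne\emptyset$ by \eqref{half}. Fix $n_0$ with $\vartheta^{n_0}\le\rho_0$.

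\emph{A finite measure.} For $\Sigma\subset\omega$ write $\CM_\Sigma=\bigcup_{O\in\Sigma}\CM_O$. Let $Y$ be the set of pairs $(\omega,\Sigma)$ such that $\Sigma$ contains a disc $O_*$ centred at the origin, which carries a trapped curve $W$ with
\begin{equation}\label{Y}
|W|\ge\rho_0,\qquad m_W\{z_n\in\CM_\Sigma\}\ge|W|/2\quad\text{for all }n\ge n_0 .
\end{equation}
Being trapped passes to limits. So does \eqref{Y}, because $T^n$ is smooth at all but finitely many points of the limit curve. Thus $Y$ is compact. By \eqref{half} it contains the pair $(\omega_0,\Sigma_0)$ recentred at any disc of $\Sigma_0$.

The number $\mathsf n(s)$ of discs of $\Sigma_0$ centred in $B(0,s)$ grows at most quadratically. Hence there are radii $s_j$ with $\mathsf n(s_j+j)/\mathsf n(s_j-j)\to1$. Recentre at a disc chosen uniformly among those counted by $\mathsf n(s_j)$, and let $\nu$ be a limit point of the resulting laws on $Y$. For every translation invariant Borel function $F\ge0$,
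\begin{equation}\label{mtp}
\int\sum_{O\in\Sigma}F(\omega,\Sigma,O_*,O)\,d\nu=\int\sum_{O\in\Sigma}F(\omega,\Sigma,O,O_*)\,d\nu .
\end{equation}
Indeed, the choice of $s_j$ gives this for continuous $F$ vanishing when the two discs are far apart, and both sides are Radon measures in $F$.

Let $\widehat Y=\{(\omega,\Sigma,z):(\omega,\Sigma)\in Y,\ z\in\CM_{O_*}\}$, with the finite measure $d\nu\,d\mu$. Let $\widehat T$ be the first return to $\CM_\Sigma$, followed by recentring. Where it is defined, $\widehat T$ is injective, and it preserves the measure by \eqref{mtp} and the invariance of $\mu$. As the measure is finite, the set where all forward iterates exist agrees almost everywhere with the set where all backward iterates exist.

\emph{Hopf's argument.} Let $f$ be continuous on $\widehat Y$. Let $f^\pm$ be the upper limits of its forward and backward Birkhoff averages, with the value $\infty$ if the corresponding iterates do not all exist. Then $f^+=f^-$ almost everywhere. The points of a stable manifold hit the same discs and are asymptotic, so $f^+$ is constant on it. Likewise $f^-$ is constant on unstable manifolds. By (F3), $f^+$ is almost everywhere constant on almost every fibre $\CM_{O_*}$.

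This constant is finite. Indeed, by \eqref{Y} a subset of $W$ of positive length returns infinitely often to $\CM_\Sigma$, and we apply (F2). So $\widehat T$ is an automorphism. By density of the continuous functions, each invariant set is null or conull in almost every fibre.

The points whose $\widehat T$-orbit visits $G_\rho$ infinitely often form an invariant set. It contains almost all of $G_\rho$, by Poincar\'e's theorem. By Lemma~\ref{G}, for almost every $(\omega,\Sigma)$ there is thus a rational $\rho$ such that almost every $z\in\CM_{O_*}$ visits $G_\rho$ infinitely often. By (F2), the trapped curve $W$ meets the stable manifold of a typical such point. This gives $W\to\CN$, a contradiction.
\end{proof}

\subsection{Turning back}

\begin{lemma}\label{uturn}
If $z$ is typical and the unstable curves $W,W'$ both meet $W^s(z)$, then $W\to\iota W'$.
\end{lemma}
\begin{proof}
Choose $\rho>0$ such that $u_m(z)\ge\rho$ for infinitely many $m$, and take such an $m$ very large. Let $y,y'$ be the two intersection points. Let $A$ be a large constant, and let $\eps$ be much smaller than $\rho/A$. By \eqref{pesin}, $T^mW$ and $T^mW'$ contain smooth images $W_m$ and $W'_m$ of radii $\eps$ and $A\eps$, centred at $y_m$ and $y'_m$.

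Each $x\in W_m$ is joined to the middle half of $W'_m$ by a straight stable segment $\sigma$. We claim that $|\sigma|\le C\Lambda^{-m/3}$. For $j\le m/3$, the $j$th preimages of the ends of $\sigma$ lie within $C(A\eps\Lambda^{-j}+\Lambda^{j-m})$ of $z_{m-j}$. If $T^{-j}$ is smooth on $\sigma$, then $T^{-j}\sigma$ is a stable curve with these ends. It therefore lies at distance less than $\rho\Lambda^{-j}\le d'(z_{m-j})$ from $z_{m-j}$, and $T^{-j-1}$ is smooth on $\sigma$. By induction $T^{-\lfloor m/3\rfloor}$ is smooth on $\sigma$, and the claim follows from its expansion.

By Lemma~\ref{headon} and compactness, there is $K$ depending only on $\eps$ with the following property. There are $n\le K$ and a point $x$ at which $W_m$ has radius at least $1/K$, such that $x_n\in\CN$ and $d(x_k)\ge1/K$ for $k<n$. Then $x_{n+j}=\iota x_{n-j}$ for $j\le n$. By \eqref{square} and Lemma~\ref{size}, the radius of $T^{2n}W_m$ at $\iota x$ is bounded below independently of $m$. By the claim, this curve crosses $\iota W'_m$ when $m$ is large. Finally, $T^m$ maps $\iota W'_m$ smoothly into $\iota W'$.
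\end{proof}

\begin{proof}[Proof of Proposition~\ref{connect}]
Fix $W$. Let $A^+$ be the set of $z$ such that $W\to W^s(z)$. Let $A^-$ be the set of $z$ having an unstable manifold, and such that $W\to V$ for every stable curve $V$ meeting $W^u(z)$. These are unions of stable and of unstable manifolds respectively.

Assume that $z$ and $\iota z$ are typical. If $z\in A^-$, then $z\in A^+$. Conversely, if $z\in A^+$, a smooth image of a subarc of $W$ meets $W^s(z)$. Lemma~\ref{uturn} with $W'=W^u(z)$ gives a further image which meets $W^s(\iota z)$. If $V$ meets $W^u(z)$, the same lemma at $\iota z$, with $W'=\iota V$, gives $W\to V$. So $z\in A^-$.

By (F3), $A^+$ is null or conull in each $\CM_O$. By (F2) it is conull on the disc of $W$. Moreover $TA^+\subset A^+$, and any two discs are linked by a chain in which consecutive discs are joined by an open set of flights. So $A^+$ and $A^-$ are conull in $\CM$. By (F2) in reversed time, every stable curve meets $W^u(z)$ for some $z\in A^-$.
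\end{proof}

\subsection{Routes}

\begin{lemma}\label{unif}
For every $\rho>0$ there is $K$ such that, in every table, the following holds whenever $|O-P|\le1/\rho$ and $W\subset\CM_O$ is an unstable curve with $|W|\ge\rho$.

(a) If $V\subset\CM_P$ is a stable curve with $|V|\ge\rho$, then $W$ has a branch of order at most $K$ and length at least $1/K$, whose image has radius at least $1/K$ at a point of $V$.

(b) $W$ has a branch of order at most $K$ and length at least $1/K$, whose image is a long curve in $\CM_P$.
\end{lemma}
\begin{proof}
Part (a) follows from Proposition~\ref{connect} by compactness, since a small arc around a connecting orbit is a branch.

For (b), consider the shortest segment from $P$ to another disc. Every third disc is at distance at least $\tau_0/2$ from this segment. So the orbit of period two along it satisfies $d\ge\delta_*$, where $\delta_*$ depends only on $r_0,\tau_0,\tau_1$. For even $n$, Lemma~\ref{clear}(b) gives a stable curve of length at least $c\delta_*$ in $\CM_P$. We connect $W$ to it by (a), with a constant independent of $n$. For $n$ large, Lemma~\ref{clear}(a) then gives an image of radius at least $c\delta_*^2$ in $\CM_P$. It is long, provided we have chosen $\rho_0<c\delta_*^2$.
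\end{proof}

A \emph{route} from $W$ to $P$ is a finite family of disjoint branches of $W$, possibly of different orders, whose images are long curves in $\CM_P$. Its \emph{mass} is the total length of the branches. The \emph{duration} of a branch of order $n$ is the supremum of $t_n$ on it, and that of a route is the largest duration of its branches. We set
\[
Q(O,P,t)=c_*\inf_W\ \sup\{\text{masses of routes from $W$ to $P$ of duration}<t\},
\]
where $W$ runs over the long curves in $\CM_O$. The supremum is lower semicontinuous in $(\omega,W)$, and $W$ ranges over a $\sigma$-compact set, so $Q$ is measurable in $\omega$.

Suppose that we prolong each branch of a route by a route of mass at least $q$ issued from its image. By bounded distortion, the mass is multiplied by at least $cq$. Hence we may fix $c_*$ so small that $Q\le1$ and
\begin{equation}\label{super}
Q(O,P',t+s)\ge Q(O,P,t)\,Q(P,P',s).
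\end{equation}
Applying Lemma~\ref{unif}(b) along the discs met by a segment from $O$ to $P$, we get
\begin{equation}\label{ellip}
Q\big(O,P,C(1+|O-P|)\big)\ge e^{-C(1+|O-P|)} .
\end{equation}

\section{Comparison of tame orbits with routes}\label{s-tame}

Routes give lower bounds on probabilities. We now show that they also give upper bounds, first for clear segments and then for orbits which can be cut into few of them.

For $E\subset\CM$ we set
\[
\|E\|_n=\sup_W\sum_U\ \sup_{z\in U\cap E}\frac1{J_n(z)},
\]
where $W$ runs over the unstable curves, and $U$ over the maximal subarcs of $W$ on which $T^n$ is smooth. This quantity is subadditive in $E$, and
\begin{equation}\label{norm}
\mu(E\cap\CM_O)\le C\|E\|_n,\quad\|E\cap T^{-n}E'\|_{n+m}\le C\|E\|_n\|E'\|_m,\quad\|\CM\|_n\le C.
\end{equation}
The first bound follows from $|T^nU|\le C$ and Fubini's theorem, the second from the multiplicativity of $J_n$, and the third from (F1) and bounded distortion.

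\subsection{The case of clear segments}

\begin{proposition}\label{block}
For every $\delta>0$ there is $K(\delta)\ge1$ with the following property. Let $E$ be the set of $z\in\CM_O$ such that $z_0,\dots,z_n$ is $\delta$-clear, $z_n\in\CM_P$ and $t_n(z)\le t$. Then every long curve $W\subset\CM_O$ has a route to $P$ of mass at least $\|E\|_n/K(\delta)$ and duration less than $t+K(\delta)$, whose orders differ from $n$ by at most $K(\delta)$.
\end{proposition}
\begin{proof}
We may assume that $E\ne\emptyset$. Let $N$ be a large integer depending on $\delta$. If $n\le N$, the result follows from Lemma~\ref{unif}(b) and \eqref{norm}. Assume that $n>N$ and set $\delta'=\delta\Lambda^{-N/4}$. For $z\in E$, both $z_0,\dots,z_N$ and $z_N,\dots,z_n$ are $\delta'$-clear.

Take a curve $W_0$ which nearly attains $\|E\|_n$, and a nearly optimal point of $E$ in each of its subarcs $U$ meeting $E$. Cut $\CM_O$ into cells of small diameter, depending on $\delta$ and $N$, and keep the best cell. We obtain a finite set $Z\subset E\cap W_0$, with at most one point in each $U$, such that
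\[
\sum_{z\in Z}\frac1{J_n(z)}\ge c(\delta)\|E\|_n,\qquad|z_k-z'_k|\le\delta\Lambda^{-N}\quad(z,z'\in Z,\ k\le N).
\]

\emph{Entrance.} Fix a point of $Z$ and its stable curve $V$ from Lemma~\ref{clear}(b). By Lemma~\ref{unif}(a), the image of a branch of $W$ has radius at least $1/K_1$ at some $y\in V$, where $K_1$ depends on $\delta$ but not on $N$. Apply Lemma~\ref{clear}(a) to $y_0,\dots,y_N$. If $N$ is large, we get a branch of $W$ whose image $W'$ has radius at least $c\delta'^2$ at $y_N$. Its order and its expansion are bounded in terms of $\delta$.

\emph{Shadowing.} For $z\in Z$ we have $|z_N-y_N|\le2\delta\Lambda^{-N}$, which is much smaller than $\delta'^2$ if $N$ is large. So the stable curve given by Lemma~\ref{clear}(b) for $z_N,\dots,z_n$ meets $W'$, at a point $x$ where $W'$ has radius at least $c\delta'^2$. The segment $x_0,\dots,x_{n-N}$ is $\delta'/2$-clear, and $J_{n-N}(x)\le CJ_n(z)$. Lemma~\ref{clear}(a) gives a branch $U_z\ni x$ of $W'$, of order $n-N$ and duration at most $t+C$. Its image lies in $\CM_P$ and has length at least $c\delta'^2$. Hence $|U_z|\ge c\delta'^2/J_n(z)$.

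\emph{Disjointness.} Suppose that $U_z\cap U_{z'}\ne\emptyset$. Then $|z_k-z'_k|\le4c_0\delta_k$ for all $k\le n$, by Lemma~\ref{clear} for $k\ge N$ and by the choice of $Z$ for $k\le N$. If $T^k$ is smooth on the arc of $W_0$ between $z$ and $z'$, the $k$th image of this arc has length at most $C|z_k-z'_k|<\delta_k$. It therefore avoids $\CS$. By induction $T^n$ is smooth on the arc, and so $z=z'$.

It remains to prolong each $U_z$ by Lemma~\ref{unif}(b) and to pull the resulting branches back to $W$. This changes masses, orders and durations only by factors or terms depending on $\delta$.
\end{proof}

\subsection{The case of tame segments}

Set $R=36/\tau_0$. By a \emph{ball of the covering} we mean an open ball of radius $R$ centred in $R\mathbb Z^2$. Every point lies in at least one and at most four of them.

Given a segment $z_0,\dots,z_n$, we call $k$ an \emph{entrance time} if some ball of the covering contains the centre of $O_k$ and none of the centres of $O_0,\dots,O_{k-1}$. Let $0=f_0<f_1<\cdots$ be the entrance times. They cut $\{0,\dots,n\}$ into \emph{stretches} $[f_i,f_{i+1})$, the last of which ends with $n$. Let $H_i$ be the maximum of $-\log d(z_k)$ on the $i$th stretch. The segment is \emph{$L$-tame} if
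\[
\sum_{i\ge2}H_i\le Ln,
\]
and \emph{$L$-wild} otherwise.

\begin{lemma}\label{cut}
Let $L,\eps>0$. There is a finite set $\Delta\subset(0,1)$ such that the following holds for all large $n$. Every $L$-tame segment contains, for some $\delta\in\Delta$, disjoint $\delta$-clear subsegments $[a_1,b_1]<\dots<[a_p,b_p]$ with
\[
(p+1)K(\delta)\le2\eps n,\qquad\sum_{l=0}^p|O_{a_{l+1}}-O_{b_l}|\le C\eps n,
\]
where $b_0=0$ and $a_{p+1}=n$.
\end{lemma}
\begin{proof}
Let $\gamma=\frac14\log\Lambda$, and let $\sigma_i$ be the length of the $i$th stretch plus $H_i/\gamma$. Then $\sum_{i\ge2}\sigma_i\le L'n$, with $L'=1+L/\gamma$. Define
\[
A_1=1,\qquad A_{j+1}=A_j+L'K(e^{-\gamma A_j})/\eps .
\]
For some $j\le\lceil L'/\eps\rceil$, the $\sigma_i$ with $i\ge2$ which lie in $(A_j,A_{j+1}]$ have sum at most $\eps n$. Call these stretches \emph{medium}, and set $\delta=e^{-\gamma A_j}$. Call a stretch \emph{huge} if $i\le1$ or $\sigma_i>A_{j+1}$. There are at most $2+\eps n/K(\delta)$ huge stretches.

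We remove them by erasing loops backwards, starting from $b=n$ and stopping when $b<0$.
\begin{itemize}
\item If $b$ is not in a huge stretch, keep the longest interval $[a,b]$ which avoids the huge stretches, and replace $b$ by $a-1$.
\item Otherwise, take a ball of the covering which contains the centre of $O_b$. Let $f\le b$ be the time at which it was first entered, and replace $b$ by $f-1$.
\end{itemize}
In the second case $f$ is an entrance time, so we leave the current stretch, and $|O_b-O_f|\le2R$. Thus each huge stretch is used at most once. The number of intervals kept is at most $3+\eps n/K(\delta)$, and the displacements between them add up to at most $C\eps n$.

The times within $\sigma_i$ of some medium stretch $i$ form a set $D$ with at most $3\eps n$ elements. Shrink each kept interval until both ends are outside $D$, and drop it if it is contained in $D$. This adds at most $C\eps n$ to the displacements. Let $k$ belong to a remaining interval $[a,b]$. If $k$ is in a medium stretch $i$, then $\gamma\min(k-a,b-k)\ge\gamma\sigma_i\ge H_i$. Otherwise $d(z_k)\ge\delta$. So $[a,b]$ is $\delta$-clear.
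\end{proof}

\begin{proposition}\label{tame}
Let $L,\eps>0$. For all $n$ large enough, the following holds in every table and for all $O,P,t$. The set $E$ of $z\in\CM_O$ such that $z_0,\dots,z_n$ is $L$-tame, $z_n\in\CM_P$ and $t_n(z)\le t$ satisfies
\[
\|E\|_n\le e^{\eps n}Q(O,P,t+\eps n).
\]
\end{proposition}
\begin{proof}
Apply Lemma~\ref{cut} with a small $\eta$ in place of $\eps$. Split $E$ according to $\delta$, the times $a_l,b_l$, the discs $O_{a_l},O_{b_l}$, and the integers $s_l=\lceil t_{b_l}-t_{a_l}\rceil$.

As $p\le2\eta n$, there are at most $e^{C\eta|\log\eta|n}$ choices for $\delta$ and the times. If the successive differences of the times are $n_0,\dots,n_{2p}$, there are at most $\prod_lC(n_l+1)^3$ choices for the other data. By concavity of the logarithm this is again at most $e^{C\eta|\log\eta|n}$.

Write $K=K(\delta)$. By \eqref{norm} and Proposition~\ref{block}, each part of $E$ has norm at most
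\[
C(CK)^p\prod_{l=1}^pQ(O_{a_l},O_{b_l},s_l+K).
\]
We fill the gaps from $O_{b_l}$ to $O_{a_{l+1}}$ by \eqref{ellip}, and use \eqref{super}. Since $\sum s_l\le t+p$, the last expression is at most $e^{C\eta n}Q(O,P,t+C\eta n)$. It suffices to take $\eta$ small.
\end{proof}

\section{Superexponential bound for wild orbits}\label{s-wild}

Each time the particle enters a new ball of the covering, it meets discs which have not yet influenced it. We show that their positions make a very close tangency unlikely, however long the stretch is. The dependence on these positions may be degenerate to first order, because a disc can be hit many times. We use analyticity instead of a derivative.

\subsection{Dependence of an orbit on the new discs}

Consider an oriented line with direction $v=(\cos\psi,\sin\psi)$, and let $v^\perp=(-\sin\psi,\cos\psi)$. Its \emph{impact parameter} with respect to a disc $(o,r)$ is $p=(q-o)\cdot v^\perp$, where $q$ is any point of the line. A reflection on this disc preserves $p$, and increases $\psi$ by the angle $\theta\in(0,2\pi)$ such that $p=r\cos(\theta/2)$. A \emph{virtual orbit} is obtained by reflecting a line on a given list of discs, in order, ignoring all other obstacles.

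\begin{lemma}\label{remez}
There are constants $\beta>0$ and $0<\eps_*\le\min(r_0,\tau_0/4)$ with the following property, for every $m\ge1$. Let $O_1,\dots,O_{m+1}$ be discs with radii $r_k\in[r_0,1]$. Repetitions are allowed, but distinct discs are at least $\tau_0$ apart, and $0<|O_{k+1}-O_k|\le\tau_1+2$. Let $B$ be an open ball of radius $R$ containing the centre of $O_1$, and let $\mathbf o^0$ be the vector of the distinct centres lying in $B$.

Assume that a line $\ell$ has a virtual orbit along $O_1,\dots,O_m$, whose last line has impact parameter $p^0$ with respect to $O_{m+1}$, with $|p^0|\le r_{m+1}+\tau_0/4$. Move the centres lying in $B$ to $\mathbf o$, with $|\mathbf o-\mathbf o^0|_\infty\le\eps_*$, and let $\eta\le\eps_*$. Consider the $\mathbf o$ for which $\ell$ still has such a virtual orbit, with all directions changed by at most $\eps_*$ and the last impact parameter changed by at most $\eta$. They form a set of Lebesgue measure at most $C\eta^\beta$.
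\end{lemma}
\begin{proof}
\emph{The equations.} Let $\psi_0$ be the direction of $\ell$, let $\psi_k$ be the direction after the $k$th reflection, and let $o_k$ be the centre of $O_k$. For $1\le k\le m$ set
\[
p_k=r_k\cos\frac{\psi_k-\psi_{k-1}}2,\qquad b_k=r_k\sin\frac{\psi_k-\psi_{k-1}}2,
\]
and set $p_{m+1}=p$, $b_{m+1}=0$. A virtual orbit with last impact parameter $p$ satisfies
\begin{equation}\label{syst}
p_{k+1}-p_k+(o_{k+1}-o_k)\cdot v_k^\perp=0\qquad(1\le k\le m).
\end{equation}
If $q$ is a point of $\ell$, it also satisfies $\Phi=0$, where
\[
\Phi=p_1-(q-o_1)\cdot v_0^\perp .
\]
We regard \eqref{syst} as an analytic system in $\psi=(\psi_1,\dots,\psi_m)$, with parameters $(\mathbf o,p)$. We allow real solutions which are not orbits, like the ghost orbits familiar in the study of periodic billiard trajectories.

The Jacobian matrix of \eqref{syst} in $\psi$ is tridiagonal. In row $k$, the diagonal entry is $\frac12(b_k+b_{k+1})-D_k$, where $D_k=(o_{k+1}-o_k)\cdot v_k$. The other entries, when present, are $-b_k/2$ and $-b_{k+1}/2$.

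Take any real solution with $p=p^0$, for which consecutive discs are at least $\tau_0/2$ apart. For $k<m$, the line $o_k+p_kv_k^\perp+\R v_k$ cuts $O_k$ and $O_{k+1}$ in chords of half-lengths $|b_k|$ and $|b_{k+1}|$, whose midpoints are $|D_k|$ apart. For $k=m$, the second chord is replaced by a point within $\tau_0/4$ of $O_{m+1}$. In both cases
\[
|D_k|-|b_k|-|b_{k+1}|\ge\tau_0/4 .
\]
So the matrix is diagonally dominant, and its inverse has norm at most $4/\tau_0$ on $\ell^\infty$.

As long as $|o_{k+1}-o_k|\le C$, the derivatives of order one and two of \eqref{syst} are bounded in the $\ell^\infty$ norms on a complex unit neighbourhood. The implicit function theorem thus gives constants $0<\eps_1<\eps_2$, independent of $m$, with the following property. For complex parameters within $\eps_1$ of those of such a real solution, there is exactly one solution within $\eps_2$ of it. This solution is holomorphic in the parameters, and real when they are real. In this way $\Phi$ becomes a holomorphic function of $(\mathbf o,p)$.

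\emph{The function $\Phi$ is not small.} Take the centre of $B$ as origin, and keep $p=p^0$. We move $\mathbf o$ along a path of length at most $9$ in $\ell^\infty$. First multiply it by a factor $\kappa$ decreasing from $1$ to $1-6/R$. For $o\in B$ and $o'\notin B$,
\[
|o'-\kappa o|^2=\kappa|o'-o|^2+(1-\kappa)(|o'|^2-\kappa|o|^2)\ge\kappa|o'-o|^2 .
\]
So all distances between centres are multiplied by at least $1-\tau_0/6$, and all gaps remain at least $\tau_0/2$. The moving centres are now at distance at least $6$ from the others. Next translate them together by $\pm3v_0^\perp$, which again leaves the gaps at least $\tau_0/2$. Choose the sign so that $o_1\cdot v_0^\perp$ has changed in total by at least $3$.

The real solution continues along the whole path, and $|\Phi|\le C$ on all the corresponding polydiscs. Since $\Phi=0$ at the start and $|p_1|\le1$ throughout, we have $|\Phi|\ge1$ at the end.

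Take at most $C$ successive points of the path, at most $\eps_1/4$ apart, beginning with $\mathbf o^0$. Let $S_j(s)$ be the supremum of $|\Phi(\cdot,p^0)|$ on the polydisc of radius $s$ around the $j$th point. By Hadamard's three circles theorem,
\[
S_{j+1}(\eps_1/2)^2\le S_{j+1}(\eps_1/4)\,S_{j+1}(\eps_1)\le CS_j(\eps_1/2).
\]
Going back from the end of the path, we get $S_0(\eps_1/2)\ge c$.

\emph{Conclusion.} We use the Cartan--Remez inequality for analytic functions \cite{Br,NSV} in the following form. Let $F$ be holomorphic and bounded by $C_1$ on the unit polydisc of $\mathbb C^N$, with supremum at least $1/C_1$ on the polydisc of radius $1/2$. Then the real points of the latter where $|F|\le\eta$ have measure at most $C_2\eta^\beta$, where $C_2$ and $\beta>0$ depend only on $N$ and $C_1$.

Here $N\le C$, because the centres in $B$ are separated. Take $\eps_*\le\eps_1/2$. If $\mathbf o$ is in the set of the statement, local uniqueness gives $\Phi(\mathbf o,p)=0$ for some $p$ with $|p-p^0|\le\eta$. By Cauchy's estimate $|\Phi(\mathbf o,p^0)|\le C\eta$, and the lemma follows.
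\end{proof}

\subsection{Measure of the wild segments}

Let $\mathcal W_{n,L}$ be the set of $z$ such that $z_0,\dots,z_n$ is $L$-wild.

\begin{proposition}\label{wild}
Assume (H2). For every $A$ there is $L$ such that, almost surely, for all large $n$ and every disc $O$ centred in $B(0,n^2)$, we have $\mu(\mathcal W_{n,L}\cap\CM_O)\le e^{-An}$.
\end{proposition}
\begin{proof}
By Markov's inequality and the Borel--Cantelli lemma, it is enough to prove that
\begin{equation}\label{annealed}
\mathbb E\sum_O\mu(\mathcal W_{n,L}\cap\CM_O)\le e^{(C-cL)n},
\end{equation}
where $O$ runs over the discs centred in a given unit square. We ignore the null set of orbits with a tangency.

\emph{Selection of near tangencies.} Say that flight $k$, the line issued from $z_k$, \emph{$\eta$-grazes} a disc $P$ of radius $r$ if $0<|P-O_k|\le\tau_1+2$ and its impact parameter is within $\eta$ of $r$ or of $-r$. If $k\ge1$ and $d(z_k)\le\eta$, with $\eta$ small, then flight $k$ $C\eta$-grazes some disc or flight $k-1$ $C\eta$-grazes $O_k$.

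Hence a wild segment has a set $\mathcal K$ of stretches $i\ge1$ with the following data. For $i\in\mathcal K$, a flight $k_i$ of stretch $i$ $e^{-g_i}$-grazes a disc $P_i$, where the $g_i$ are integers with $2e^{-g_i}\le\eps_*$ and $\sum g_i\ge(L-C)n/2$.

Let $B_i$ be a ball of the covering first entered at time $f_i$; these balls are distinct. Join $i$ to $j>i$ if $P_i$ is centred in $B_j$. Each $i$ is joined to at most four larger indices, so this graph has a colouring with five colours. Keeping the heaviest colour, we may assume that
\begin{equation}\label{colour}
\sum_{i\in\mathcal K}g_i\ge\frac{(L-C)n}{10},\qquad P_i\text{ is not centred in $B_j$ for $i<j$ in }\mathcal K.
\end{equation}
Let $\mathcal D_i$ be the set of those discs among $O_{f_i},\dots,O_{k_i},P_i$ which are centred in $B_i$. By the definition of entrance times, $\mathcal D_i$ contains none of $O_0,\dots,O_{f_i-1}$. Together with \eqref{colour}, this shows that $\mathcal D_j$ contains none of $O_0,\dots,O_{k_i},P_i$ when $i<j$ are in $\mathcal K$.

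\emph{Types.} Cut the plane into squares of side $\eps_*$, each of which contains at most one centre. Cut $\R$ into intervals of length $\eps_*$. The \emph{type} of the segment records:
\begin{itemize}
\item the squares containing the centres of $O_0,\dots,O_n$, and the intervals containing $\psi_0\in[0,2\pi),\psi_1,\dots,\psi_n$;
\item the set $\mathcal K$ and, for $i\in\mathcal K$, the times $f_i,k_i$, the ball $B_i$, the square of $P_i$, the side on which $P_i$ is grazed, and the squares of the discs of $\mathcal D_i$.
\end{itemize}
There are at most $C^n$ types.

\emph{Integration.} Fix a type which occurs, and fix the integers $g_i$. Place one disc in each square of the type. Let $E_i$ be the event that the following three conditions hold:
\begin{itemize}
\item $z_0$ has a virtual orbit along $O_1,\dots,O_{k_i}$, with directions in the recorded intervals;
\item the list $O_{f_i},\dots,O_{k_i},P_i$ satisfies the spacing conditions of Lemma~\ref{remez}, and its discs centred in $B_i$ are those of $\mathcal D_i$;
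\item flight $k_i$ $e^{-g_i}$-grazes $P_i$ on the recorded side.
\end{itemize}
By (H2), the contribution of these data to \eqref{annealed} is at most $C^n$ times the integral of $\prod_{i\in\mathcal K}\mathbf 1_{E_i}$ over the two angular coordinates of $z_0$, the radii and the centres.

The event $E_i$ does not depend on the centres of $\mathcal D_j$ for $j>i$. Also, flight $f_i-1$ does not depend on the centres of $\mathcal D_i$. We integrate over the centres of the $\mathcal D_i$ in decreasing order of $i$. When the other variables are fixed, either $E_i$ is empty, or Lemma~\ref{remez} applies with any of its points as $\mathbf o^0$ and with $\eta=2e^{-g_i}$. The contribution is therefore at most $C^n\exp(-\beta\sum g_i)$.

Finally, the sum of $\exp(-\beta\sum g_i)$ over the integers satisfying \eqref{colour} is at most $C^ne^{-\beta(L-C)n/20}$. This proves \eqref{annealed}.
\end{proof}

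\section{Existence of the Lyapunov exponents and proof of the theorem}\label{s-ldp}

We now apply the scheme of \cite{Sz,Ze} to the function $Q$.

\subsection{The shape theorem}

For $x\in\R^2$, let $O(x)$ be the disc whose centre is nearest to $x$, ties being broken lexicographically. For $\lambda>0$ we set
\[
a_\lambda(x,y)=\inf_{t>0}\big\{\lambda t-\log Q(O(x),O(y),t)\big\}.
\]
By \eqref{super} and \eqref{ellip}, $a_\lambda$ satisfies the triangle inequality and
\begin{equation}\label{lin}
0\le a_\lambda(x,y)\le C(1+\lambda)(1+|x-y|).
\end{equation}

\begin{proposition}\label{shape}
Assume (H1). There are deterministic, convex, positively homogeneous functions $\alpha_\lambda$, concave and nondecreasing in $\lambda$, with the following property. Almost surely, for every $\lambda>0$, we have $a_\lambda(tx,ty)/t\to\alpha_\lambda(y-x)$, locally uniformly in $(x,y)$.
\end{proposition}
\begin{proof}
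Fix $\lambda$. For $x=0$ and $y\in\Gamma$, the limit exists by Kingman's theorem. By \eqref{lin} it is invariant under $\Gamma$, hence deterministic. Again by \eqref{lin}, the convergence extends to all $y$, locally uniformly.

By Egorov's theorem, this convergence is uniform in $\omega$ on an event of probability at least $1-\eps$. By the ergodic theorem, for large $t$ there is a point of $\Gamma$ within $C(x,\Gamma)\sqrt\eps\,t$ of $tx$ such that the table recentred at this point lies in that event. Using \eqref{lin} and letting $\eps\to0$, we get the convergence for all $x$. The triangle inequality gives convexity.

The function $a_\lambda$ is concave and nondecreasing in $\lambda$. So the convergence for rational $\lambda$ extends to all $\lambda>0$, and the limit has the same properties.
\end{proof}

We define $I(v)=\sup_{\lambda>0}\{\alpha_\lambda(v)-\lambda\}$. It is nonnegative, convex and lower semicontinuous. By \eqref{lin}, $I(v)\le C|v|$ when $|v|\le1/C$.

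For $\xi\in\mathcal L$ and $m\ge1$, put
\[
v_l=m\Big(\xi\big(\tfrac lm\big)-\xi\big(\tfrac{l-1}m\big)\Big),\qquad\mathcal I_m(\xi)=\frac1m\sum_{l=1}^mI(v_l).
\]
By Jensen's inequality and Fatou's lemma, $\mathcal I=\sup_m\mathcal I_m$. In particular $\mathcal I$ is lower semicontinuous.

From now on we fix a table for which the conclusions of Propositions~\ref{wild} and~\ref{shape} hold, for every integer $A$. Since $\mathcal L$ is compact, it is enough to estimate the probabilities of small balls in $\mathcal L$.

\subsection{The upper bound}

Fix $\xi$, $m$, positive numbers $\lambda_1,\dots,\lambda_m$, a small $\eps$ and a large $A$. Let $L$ be given by Proposition~\ref{wild}. The law of the first collision is bounded by a multiple of $\mu$, and is carried by finitely many discs.

Assume that $\|\xi_t-\xi\|<\eps$, and cut the orbit at the first collision after each time $lt/m$. The $l$th segment has $n_l\in[ct/m,Ct/m]$ steps and lasts at most $t/m+\tau_1$. It goes from a disc $P_{l-1}$ to a disc $P_l$, where $P_l$ is within $2\eps t$ of $t\xi(l/m)$ for large $t$. The number of choices for the $n_l$ and $P_l$ is polynomial in $t$.

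Fix such a choice. By the invariance of $\mu$ and Proposition~\ref{wild}, the orbits with an $L$-wild segment have measure at most $me^{-cAt/m}$. By \eqref{norm} and Proposition~\ref{tame}, the other orbits have measure at most
\[
C^m\prod_{l=1}^me^{\eps n_l}\,Q\big(P_{l-1},P_l,\tfrac tm+\tau_1+\eps n_l\big).
\]
Now $Q(O(x),O(y),s)\le e^{\lambda s-a_\lambda(x,y)}$. We apply Proposition~\ref{shape}, let $A\to\infty$, and then let $\eps\to0$. This gives
\[
\lim_{\eps\to0}\limsup_{t\to\infty}\frac1t\log\mathbf P_\omega(\|\xi_t-\xi\|<\eps)\le-\frac1m\sum_{l=1}^m\big(\alpha_{\lambda_l}(v_l)-\lambda_l\big).
\]
Optimizing over the $\lambda_l$ and over $m$, we obtain the bound $-\mathcal I(\xi)$.

\subsection{The lower bound}

We need to travel fast enough at the right cost, and to wait almost for free.

\begin{lemma}\label{travel}
Let $I(v)<\infty$, $x\in\R^2$ and $\eps>0$. For all large $t$,
\[
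Q\big(O(tx),O(tx+tv),(1+\eps)t\big)\ge e^{-(I(v)+\eps)t}.
\]
\end{lemma}
\begin{proof}
Say that $(s,h)$ is \emph{attained} if, for every $x$, there are $s_t=st+o(t)$ such that $Q(O(tx),O(tx+tv),s_t)\ge e^{-ht-o(t)}$. Cutting the segment from $tx$ to $tx+tv$ in two and using \eqref{super}, we see that the attained pairs form a convex set. We need such a pair with $s<1+\eps$ and $h<I(v)+\eps$.

Let $f(\lambda)=\alpha_\lambda(v)$, and let $\lambda$ be a point where $f$ is differentiable. Let $s_t$ realize the infimum defining $a_\lambda(tx,tx+tv)$ up to $1$. Then $a_{\lambda'}\le a_\lambda+1+(\lambda'-\lambda)s_t$ for all $\lambda'$, which forces $s_t/t\to f'(\lambda)$. Hence $(f'(\lambda),f(\lambda)-\lambda f'(\lambda))$ is attained.

If $f'\le1$ wherever it exists, take $\lambda$ small and use $f(\lambda)\le I(v)+\lambda$. If $f'>1$ wherever it exists, then $f'\to1$ at infinity because $I(v)<\infty$. We then take $\lambda$ large and use $f(\lambda)-\lambda f'(\lambda)\le I(v)$. Otherwise $f'$ crosses the level $1$ at some $\lambda_*>0$. Take points of differentiability on both sides of $\lambda_*$, and the convex combination of their pairs with $s=1$. As both points tend to $\lambda_*$, its second coordinate tends to $f(\lambda_*)-\lambda_*\le I(v)$.
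\end{proof}

\begin{lemma}\label{wait}
For all large $n$, every long curve on a disc $O$ has a route to $O$ of mass at least $cn^{-4}$, whose orders lie in $[n,3n]$.
\end{lemma}
\begin{proof}
By \eqref{tail} there is a constant $\delta$ such that, for every $n$, half of the measure of $\CM_O$ satisfies $\min(d(z_k),d'(z_k))\ge\delta_k$ for all $k\le n$. Among these points, those with $z_n\in\CM_P$ form a set $E$ of measure at least $cn^{-2}$, for some disc $P$. The set $\iota T^nE$ has the same measure, and its points define $\delta$-clear segments from $P$ to $O$. Apply \eqref{norm} and Proposition~\ref{block} to both sets, and concatenate the routes.
\end{proof}

Let $\mathcal I(\xi)<\infty$. Fix $m$, $\eps$ and a large $n$, and call the routes of Lemma~\ref{wait} \emph{loops}. Set $t'=t/(1+\eps)$ and $P_l=O(t'\xi(l/m))$.

Start from any long curve on $P_0$ and proceed in $m$ stages. At stage $l$, prolong every branch by a route to $P_l$ of duration less than $t/m$, given by Lemma~\ref{travel} at scale $t'/m$ with $v=v_l$. Then prolong each branch by loops until its total duration exceeds $lt/m$. Each loop lasts at least $\tau_0n$, so for large $t$ there are at most $Ct/n$ rounds of loops in all. The final mass is therefore at least
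\[
\exp\Big(-t\Big(\mathcal I_m(\xi)+\eps+C\frac{\log n}n\Big)-o(t)\Big).
\]
On each final branch, stage $l$ ends on $P_l$ at time $lt/m+O(mn)$. As the speed is $1$, the corresponding paths satisfy $\|\xi_t-\xi\|\le2/m+2\eps$ for large $t$.

Since $\mathbf P_\omega$ is admissible, the law of the first collision dominates a multiple of $\mu$ on a small parallelogram foliated by unstable segments of equal length. By Lemma~\ref{unif}(b), each of these segments has a branch whose image is a long curve on $P_0$, with order and length controlled independently of $t$. We integrate over the segments and use $\mathcal I_m\le\mathcal I$. Letting $n,m\to\infty$ and $\eps\to0$, we obtain for every $\eta>0$
\[
\liminf_{t\to\infty}\frac1t\log\mathbf P_\omega(\|\xi_t-\xi\|<\eta)\ge-\mathcal I(\xi).
\]

This proves the first statement of the theorem. The second follows by the contraction principle, since $\inf\{\mathcal I(\xi):\xi(1)=v\}=I(v)$. For $|v|\le1$ this is Jensen's inequality. For $|v|>1$ both sides are infinite, because the unit speed gives $\alpha_\lambda(v)\ge\lambda|v|$. \qed

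\end{document}
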